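\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\II}{{\mathbb{I}}}
\newcommand{\MM}{{\mathbb{M}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\BB}{{\mathbb{B}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{Entire conformal foliations and Hermitian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every $C^1$ conformal foliation of Euclidean 3-space is the
boundary value of an integrable Hermitian structure on a whole half-space
in~$\R^4$. Nothing is assumed about real-analyticity, twist, or behaviour at
infinity. The conformal foliations of the round 3-sphere correspond in the same
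way to the orthogonal complex structures on the closed 4-ball.
\end{abstract}
\maketitle

\section{Introduction}
A unit vector field $U$ on an open subset of $\R^3$ is tangent to a conformal
foliation when its flow preserves the conformal structure transverse to~$U$.
For brevity we then call $U$ conformal. An integrable Hermitian structure $J$
on an open subset of $\R^4$ induces such a field on the hyperplane~$\R^3$,
namely $J$ applied to the unit normal. Baird and
Eastwood~\cite[Theorem~5 and Corollary~1]{be} identified conformal foliations
with CR submanifolds of the indefinite hyperquadric in~$\CP_3$. They deduced
that the real-analytic ones are exactly those induced by a structure $J$ defined
near the hyperplane (see also~\cite{bw}). For smooth foliations this is false.
If the twist $U\cdot\curl U$ is assumed to vanish nowhere, however, then $J$
still exists on a one-sided neighbourhood of unspecified size. This is shown by
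Baird and Wood~\cite[Proposition~S.12.5]{bw} and by Holland and
Sparling~\cite{hs}. Global classifications are known when the leaves are
straight lines~\cite{thebook} or round circles~\cite{he}.

In this article we treat arbitrary conformal foliations of the whole
of~$\R^3$, which we call entire. Our main result is Theorem~\ref{main}:
{\em if $U$ is a non-constant conformal field of class $C^k$ on~$\R^3$, where
$1\leq k\leq\infty$, then its twist vanishes nowhere and $U$ is induced by a
unique integrable Hermitian structure of class $C^k$ on the whole of one of the
two closed half-spaces.} Thus real-analyticity is dropped, the condition on the
twist becomes a conclusion, and the extension is global. It follows that the
conformal fields on $S^3$ correspond exactly to the orthogonal complex
structures on the closed $4$-ball, and that each can be deformed through
conformal fields to a Hopf field. The Lagrangian description of closed null
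$1$-forms in~\cite{be} is extended similarly in~\S\ref{forms}.

The gain in generality is substantial. In \S\ref{generic} we show that a
generic smooth conformal foliation of $S^3$ is nowhere real-analytic, which
answers a question in~\cite{hs}. The hypothesis on the domain is sharp: in
\S\ref{counter} we show that the extension theorem fails on every non-empty open
subset of $S^3$ that omits two points. The consequences for shear-free ray
congruences are recorded in~\S\ref{kerr}.

The proof has two parts. First, positivity of intersections with the lines in
the hyperquadric confines the CR submanifold to a bounded part of an affine
chart. This positivity comes from Carleman's similarity principle, as in the
theory of pseudo-holomorphic curves. Second, we extend CR functions by an
integral of Cauchy type. Showing that such an integral vanishes on one side and
then computing its jump is the method of Bochner and Martinelli. It was developed
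for boundaries of complex varieties by Harvey and Lawson~\cite{hl} and, in
projective space, by Dolbeault and Henkin~\cite{dh}. Our submanifold is not
compact, and we give a direct argument.

\section{Twistor co\"ordinates}\label{coords}
We use the conventions of~\cite[\S7]{be}, written with matrices. Identify
$(p,q,r,s)\in\R^4$ with
$$x=\begin{pmatrix}\beta&-\bar\alpha\\ \alpha&\bar\beta\end{pmatrix},\qquad
\alpha=r+is,\quad\beta=p+iq,$$
and identify scalars with multiples of the identity matrix. Then
$\R^3=\{p=0\}$ consists of the trace-free skew-Hermitian matrices. For each
non-zero $\pi\in\C^2$, the map $x\mapsto x\pi$ is a real-linear isomorphism
$\R^4\to\C^2$. The equation $n\pi=i\pi$ identifies unit vectors
$n\in S^2\subset\R^3$ with points $[\pi]\in\CP_1$. If $n=(u,v,w)$ and
$\pi=(1,z)$, then
\begin{equation}\label{stereo}
u=\frac{1-|z|^2}{1+|z|^2},\qquad v+iw=\frac{2iz}{1+|z|^2}.\end{equation}
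The maps $x\mapsto xn$ are the positively oriented orthogonal complex structures
on the vector space~$\R^4$, and $n$ is the image of $\partial/\partial p$. By a
{\em Hermitian structure\/} we mean a field $J$ of these. If either orientation
is allowed and $J$ is integrable, we speak of an
{\em orthogonal complex structure}.

Write $Z=(\xi,\pi)\in\C^2\oplus\C^2$ and set
$$\langle Z,Z'\rangle=(\pi')^*\xi+(\xi')^*\pi.$$
This Hermitian form has signature $(2,2)$. It divides $\CP_3$ into the
hyperquadric $Q=\{\langle Z,Z\rangle=0\}$ and the two open sets
$\PP^\pm=\{\pm\langle Z,Z\rangle>0\}$. The line $\II=\{\pi=0\}$ lies in~$Q$. The
lines disjoint from $\II$ are
$$L_A=\{[A\pi,\pi]\mbox{ s.t.\ }[\pi]\in\CP_1\},$$
where $A$ is a complex $2\times2$ matrix. Such a line lies in $Q$ or in
$\PP^\pm$ precisely when $A$ lies, respectively, in
$$\MM=\{A+A^*=0\}\qquad\mbox{or}\qquad\TT^\pm=\{\pm(A+A^*)>0\}.$$
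The space $\MM$ is a real form of the space of all matrices, and $\TT^\pm$ are
convex tubes over it.

The lines $L_x$, for $x\in\R^4$, together with $\II$ are the fibres of the
twistor fibration $\CP_3\to S^4$. Thus $(x,[\pi])\mapsto[x\pi,\pi]$ identifies
$\R^4\times S^2$ with $\CP_3\setminus\II$. Under this identification,
$$Q\setminus\II=\R^3\times S^2\quad\mbox{and}\quad
\PP^\pm=\{\pm p>0\}\times S^2.$$

We shall need all the lines in~$Q$. An element of $\MM$ has the form $x_0+it$
with $x_0\in\R^3$ and $t\in\R$. Since $(x_0+it)\pi=(x_0+tn)\pi$,
\begin{equation}\label{sphere}
L_{x_0+it}=\{(x_0+tn,n)\mbox{ s.t.\ }n\in S^2\}.\end{equation}
For $t\neq0$ this is a round sphere with a unit normal field. A line
$L\neq\II$ in $Q$ that meets $\II$ is spanned by vectors $(x_0\pi,\pi)$ and
$(\xi_0,0)$ with $\pi^*\xi_0=0$. Since $\pi^*x\pi=i|\pi|^2\,x\cdot n$ for
$x\in\R^3$,
\begin{equation}\label{plane}
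L\setminus\II=\{(x,n)\mbox{ s.t.\ }x\cdot n=x_0\cdot n\}\end{equation}
with $n$ fixed. This is a plane with a unit normal. The lines in $Q$ form a copy
of ${\mathrm{U}}(2)$ in which, by the Cayley transform, those of type
(\ref{sphere}) are dense.

Rotations and translations of $\R^3$ lift to linear maps of $\C^4$ that preserve
the Hermitian form. The map $x\mapsto-x$ of $\R^4$ lifts to
$(\xi,\pi)\mapsto(-\xi,\pi)$, which interchanges $\PP^+$ and~$\PP^-$.

\section{Conformal foliations and Hermitian structures}\label{local}
Where $\pi=(1,z)$, holomorphic co\"ordinates on $\CP_3$ are $z$ and
\begin{equation}\label{xi}
\xi_1=\beta-\bar\alpha z,\qquad\xi_2=\alpha+\bar\beta z.\end{equation}
The vectors of type $(0,1)$ are therefore spanned by $\partial_{\bar z}$,
$\partial_{\bar\alpha}+z\partial_\beta$, and
$\partial_{\bar\beta}-z\partial_\alpha$. Those tangent to $Q$ are spanned by
$\partial_{\bar z}$ and
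$$D_z=\partial_{\bar\alpha}-iz\partial_q+z^2\partial_\alpha.$$
We recall two facts from \cite[Theorems~4 and~5]{be}. Both are pointwise
statements about first derivatives and so hold in class~$C^1$. A Hermitian
structure, written locally as $z=\phi(x)$, is integrable if and only if its
graph is a complex surface, that is,
\begin{equation}\label{integrable}
\phi_{\bar\alpha}+\phi\phi_\beta=0\quad\mbox{and}\quad
\phi_{\bar\beta}-\phi\phi_\alpha=0.\end{equation}
A unit vector field $U$ on an open subset of $\R^3$, again written as
$z=\phi(x)$, is conformal if and only if its graph $M\subset Q$ has CR
dimension~$1$, that is,
\begin{equation}\label{conformal}D_\phi\phi=0.\end{equation}
In this case $H^{0,1}M$ denotes the line bundle of $(0,1)$-vectors tangent
to~$M$. A $C^1$ function on $M$ is {\em CR\/} if these vectors annihilate it.

We say that $U$ is {\em normalised\/} if $U(0)=(1,0,0)$. This can be arranged at
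any given point by a Euclidean motion. Then (\ref{conformal}) and (\ref{stereo})
give
\begin{equation}\label{jet}
\phi=a\alpha+bq+o(|x|)\quad\mbox{and}\quad(U\cdot\curl U)(0)=4\re a
\end{equation}
for some $a,b\in\C$. Replacing $U(x)$ by $U(-x)$ reverses the sign of the twist.

\begin{lemma}\label{unique}
Let $J$ be a Hermitian structure of class $C^1$ on a half-ball
$\{|x|<R,\ \pm p\geq0\}$, integrable in the interior. Then $J$ is real-analytic
in the interior. The field $U=J(\partial/\partial p)$ on $\{p=0\}$ is conformal
and determines~$J$. Two such structures on opposite half-balls that induce the
same $U$ form an integrable structure on the ball.
\end{lemma}
\begin{proof}
The equations (\ref{integrable}) hold up to the boundary and imply
(\ref{conformal}). In the sense of distributions they also give
$$\textstyle\phi_{\alpha\bar\alpha}+\phi_{\beta\bar\beta}
=-\frac12(\phi^2)_{\alpha\beta}+\frac12(\phi^2)_{\alpha\beta}=0.$$
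So $\phi$ is harmonic, and hence real-analytic, in the interior. Adding
$\bar\phi$ times the first equation to the second expresses
$(1+|\phi|^2)\phi_p$ in terms of $\phi$ and its derivatives along~$\R^3$. Thus
$U$ determines the Cauchy data of~$\phi$, which proves the last assertion. The
difference of two solutions on the same side with the same Cauchy data, extended
by zero, is harmonic and so vanishes. This gives uniqueness near a boundary
point, and real-analyticity gives it throughout.
\end{proof}

The next result is due to Wood~\cite{w} (see also~\cite{sv}). We include the
short proof.

\begin{lemma}\label{wood}
An integrable Hermitian structure on all of\/ $\R^4$ is constant.
\end{lemma}
\begin{proof}
Its graph is a closed complex surface in $\CP_3\setminus\II$. By the theorems of
Remmert--Stein and Chow, the closure is algebraic. It meets each $L_x$ once and
transversally, so it is a plane $\{c\,\xi+c'\pi=0\}$ for row vectors $c$
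and~$c'$. If $c\neq0$, then $cx+c'=0$ for some $x\in\R^4$ and the graph
contains~$L_x$, which is absurd. So $c=0$ and $[\pi]$ is constant.
\end{proof}

\section{Spheres and planes}\label{lines}
In this section $U$ is a conformal field of class $C^1$ on all of~$\R^3$. Its
graph $M$ is a closed submanifold of $\R^3\times S^2$ of codimension~$2$. We
co-orient $M$ by the complex orientation of the twistor fibres. An isolated
intersection of $M$ with a line in $Q$ then has an intersection index.

\begin{lemma}\label{positive}
Let $L\neq\II$ be a line in $Q$ such that $L\setminus\II\not\subset M$. Then each
point of $L\cap M$ is isolated and has positive index. The index is $1$ only if
the intersection is transverse.
\end{lemma}
\begin{proof}
Normalise $U$ at a point of intersection. Nearby, $M$ and its co-orientation are
defined by the function $g=z-\phi(x)$. We have $\partial_{\bar z}g=0$ and,
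by~(\ref{conformal}),
$$D_zg=-(D_z-D_\phi)\phi=\big(i\phi_q-(z+\phi)\phi_\alpha\big)g.$$
Let $\zeta$ be a holomorphic co\"ordinate on $L$ centred at our point. Since
$\partial/\partial\bar\zeta$ is a combination of $\partial_{\bar z}$ and~$D_z$,
the restriction of $g$ to $L$ satisfies $\partial g/\partial\bar\zeta=cg$ with
$c$ continuous. Let $\gamma$ be the Cauchy transform of $c$ over a small disc. It
is continuous, has locally square-integrable derivatives, and satisfies
$\partial\gamma/\partial\bar\zeta=c$. Hence $e^{-\gamma}g$ is holomorphic.

Consequently, either $g$ vanishes near $0$ on~$L$, or
$g=c_0\zeta^j+o(|\zeta|^j)$ with $c_0\neq0$ and $j\geq1$. In the second case the
index is~$j$, and $j=1$ gives transversality. The dichotomy also shows that the
points at which the first case occurs form an open and closed subset of the
connected set $L\setminus\II$. By hypothesis this subset is empty.
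\end{proof}

\begin{thm}\label{once}
For each $X\in\MM$, the line $L_X$ meets $M$ exactly once, and transversally
in~$Q$. If $U$ is not constant, then every line in $Q$ meets $M$ at most once,
and transversally.
\end{thm}
\begin{proof}
A line (\ref{sphere}) is not contained in~$M$. This is clear for $t=0$. For
$t\neq0$ it holds because the unit normal of a sphere does not extend to a
continuous unit vector field on the ball. Letting $t$ tend to zero gives a
homotopy in $\R^3\times S^2$ from this line to a twistor fibre, so its
intersection number with $M$ is~$1$. Lemma~\ref{positive} now gives the first
assertion.

Let $L$ be a line of type~(\ref{plane}), and suppose first that
$L\setminus\II\not\subset M$. Sums of local indices persist under small
perturbations of~$L$, and $L$ is a limit of lines~(\ref{sphere}). By
Lemma~\ref{positive}, therefore, $L$ meets $M$ at most once, and transversally.

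Suppose instead that $L\setminus\II\subset M$, so that $U=n$ along a plane
orthogonal to~$n$. If $U(x)\neq n$ for some $x\in\R^3$, then
$(n-U(x))\cdot n>0$. Hence $x'=x+t(n-U(x))$ lies on this plane for some
$t\in\R$. The line (\ref{sphere}) with $x_0=x-tU(x)$ then contains the two
distinct points $(x,U(x))$ and $(x',n)$ of~$M$. This contradicts the first
assertion, so $U$ is constant.
\end{proof}

\begin{cor}\label{twist}
If $U$ is not constant, then its twist vanishes nowhere.
\end{cor}
\begin{proof}
Normalise $U$ at a point where the twist vanishes. Then $\re a=0$
in~(\ref{jet}), so the line $\{\xi_1=0,\ z=a\xi_2\}$ lies in~$Q$. On the tangent
space to $M$ over the origin we have $d\xi_1=i\,dq$, $d\xi_2=d\alpha$, and
$dz=a\,d\alpha+b\,dq$. The line is thus tangent to~$M$, contrary to
Theorem~\ref{once}.
\end{proof}

Let $\overline M\subset M\cup\II$ denote the closure of $M$ in~$\CP_3$. The next
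lemma supplies all the control at infinity that we need.

\begin{lemma}\label{chart}
Suppose that $U$ is normalised and has negative twist. For all sufficiently small
$\epsilon>0$, the linear form
$$\lambda=\xi_1+\epsilon\pi_1$$
has no zero on~$\overline M$.
\end{lemma}
\begin{proof}
Let $W$ be the point of $M$ over the origin, represented by $\xi=0$ and
$\pi=(1,0)$. Then $\langle Z,W\rangle=\xi_1$. We claim that $W$ is the only zero
of $\xi_1$ on~$\overline M$. If $Z$ were another, the line $L$ through $W$ and
$Z$ would lie in~$Q$. By Theorem~\ref{once} it would meet $M$ transversally
at~$W$. Choose $Z_j\in M$ tending to~$Z$. Since ${\mathrm{U}}(2,2)$ acts
transitively on~$Q$, there are lines $L_j\subset Q$ through $Z_j$ tending
to~$L$. For large~$j$, the line $L_j$ meets $M$ both near $W$ and at~$Z_j$. This
contradicts Theorem~\ref{once} and proves the claim.

Near $W$ on $M$ take $\pi_1=1$, so that $\xi_1=iq-\bar\alpha\phi$. At points near
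$W$ where $\xi_1$ is real we have $q=O(|\alpha|^2)$, and then (\ref{jet}) gives
$$\xi_1=-\big(\re a+o(1)\big)|\alpha|^2\geq0.$$
So there is a neighbourhood of $W$ in $\overline M$ on which $\lambda$ has no zero
for any $\epsilon>0$. On its compact complement $\xi_1$ has no zero, and so
neither has $\lambda$ when $\epsilon$ is small.
\end{proof}

\section{The extension of CR functions}\label{extension}
Let $U$ be a normalised conformal field of class $C^k$ on~$\R^3$ with negative
twist, where $1\leq k\leq\infty$. Fix $\epsilon$ as in Lemma~\ref{chart}. We
regard $\overline M$ as a compact subset of the affine hyperplane
$\{\lambda=1\}\subset\C^4$, so that the components of $\xi$ and $\pi$ are bounded
CR functions on~$M$. By Theorem~\ref{once} and the implicit function theorem,
there is a $C^k$ map
$$m:\MM\to M\quad\mbox{defined by}\quad L_X\cap M=\{m(X)\}.$$

We say that a holomorphic function $G$ on $\TT^+$ has {\em boundary value\/}
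$G_0$ if $G(X+p)\to G_0(X)$ as $p\downarrow0$, locally uniformly in $X\in\MM$.
The boundary value determines~$G$. Indeed, if $G_0=0$, then $G(X+\zeta)=0$ for
$\re\zeta>0$ by Schwarz reflection. So $G$ vanishes on $\MM+1$ and hence
everywhere. Since $\MM$ is a real form of the space of matrices, the operators
$\partial/\partial A_{ij}$ also act on functions on~$\MM$.

\begin{thm}\label{extend}
Let $f$ be a CR function of class $C^k$ on~$M$. Then $f\circ m$ is the boundary
value of a holomorphic function $\hat f$ on~$\TT^+$. The derivatives of $\hat f$
of order at most $k$ have the corresponding derivatives of $f\circ m$ as their
boundary values.
\end{thm}
\begin{proof}
For a matrix $A$ define $y_A:\C^4\to\C^2$ by $y_A(Z)=\xi-A\pi$. Its zero set
is~$L_A$. On $\overline M$ the first component of $y_{-\epsilon}$ equals $1$ and
the second is bounded. We may therefore choose $\delta>0$ so that
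$y_{-\epsilon}(\overline M)$ misses the closed cone
$$\Gamma=\{y\in\C^2\mbox{ s.t.\ }|y_1|\leq\delta|y_2|\}.$$
Let $\sigma$ be a smooth $2$-form on $\C$ with integral~$1$, supported in the
disc of radius~$\delta$. On $\C^2\setminus\{0\}$ put
$$\kappa=\frac1{2\pi i}\,\frac{dy_2}{y_2}\wedge(y_1/y_2)^*\sigma,$$
extended by zero outside~$\Gamma$. This is a smooth closed form of type $(2,1)$.
It satisfies $|\kappa|\leq C|y|^{-3}$, and its integral over a sphere about the
origin is~$\pm1$. For $A\in\TT^+\cup\TT^-$ the map $y_A$ has no zero on~$M$, and
we define
\begin{equation}\label{transform}
{\mathcal C}f(A)=\int_Mf\;y_A^*\kappa.\end{equation}
On $\overline M\setminus M$ we have $\pi=0$, so there
$y_A=y_{-\epsilon}\notin\Gamma$ for every~$A$. It follows that, as $A$ ranges over
any bounded set of matrices, the sets $M\cap y_A^{-1}(\Gamma)$ lie in a fixed
compact subset of~$M$. In particular, (\ref{transform}) converges and is smooth
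in~$A$, whatever the growth of~$f$.

\smallskip\noindent{\em Step 1: ${\mathcal C}f$ is holomorphic, and vanishes
on~$\TT^-$.}
Fix matrices $A\in\TT^\pm$ and~$B$. Pull back $\kappa$ by the holomorphic map
$(Z,\zeta)\mapsto y_{A+\zeta B}(Z)$, contract with $\partial/\partial\bar\zeta$,
and restrict to $\zeta=0$. The result is a form $\gamma$ of type~$(2,0)$ near $M$
whose support meets $M$ in a compact set. By Cartan's formula and Stokes'
theorem,
$$\frac{\partial}{\partial\bar\zeta}\Big|_{\zeta=0}{\mathcal C}f(A+\zeta B)
=\int_Mf\,d\gamma=-\int_Mdf\wedge\gamma.$$
The last integrand is a $3$-form on a $3$-manifold whose contraction with
$H^{0,1}M$ is zero. It therefore vanishes, and ${\mathcal C}f$ is holomorphic. For
$A$ near $-\epsilon\in\TT^-$, the compact set $y_A(\overline M)$ misses $\Gamma$
and so ${\mathcal C}f(A)=0$. As $\TT^-$ is connected, ${\mathcal C}f=0$ throughout
$\TT^-$.

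\smallskip\noindent{\em Step 2: ${\mathcal C}1=\pm1$ on~$\TT^+$.}
When $f=1$, the same calculation applies to $\partial/\partial\zeta$, so
${\mathcal C}1$ is constant on~$\TT^+$. Consider the map
$$M\times[-1,1]\to\C^2,\qquad(Z,p)\mapsto y_p(Z)=(x-p)\pi,$$
where $Z=(x\pi,\pi)$. Its only zero is at $x=0$, $p=0$, and there it is a local
diffeomorphism. Remove a small ball about this point and apply Stokes' theorem to
the pull-back of~$\kappa$. We find that the values of ${\mathcal C}1$ at $A=1$ and
$A=-1$ differ by~$\pm1$. The second value is zero by Step~1. We orient $M$ so that
${\mathcal C}1=1$ on~$\TT^+$, and we define $\hat f={\mathcal C}f$ there.

\smallskip\noindent{\em Step 3: the boundary value.}
Let $K$ be the closed cone of Hermitian matrices $Y$ with $Y\geq\frac12\|Y\|$,
where $\|Y\|$ is the operator norm. We claim that, for $X$ and $Z$ in compact
subsets of $\MM$ and~$M$, there is a constant $c>0$ such that
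\begin{equation}\label{estimate}
c\,|Z-m(X)|\leq|y_X(Z)|\leq3\,|y_{X+Y}(Z)|\quad\mbox{for all }Y\in K\cup-K.
\end{equation}
If the first inequality failed, there would be sequences $X_j\to X$ and
$Z_j\to Z$ along which $|y_{X_j}(Z_j)|/|Z_j-m(X_j)|\to0$. Then $y_X(Z)=0$, so
$Z=m(X)$. The directions of the chords $Z_j-m(X_j)$ would accumulate at a
non-zero tangent vector to $M$ killed by~$y_X$, contrary to transversality. For
the second inequality, note that $\re\pi^*\xi=0$ on~$Q$, whence
$\re\pi^*y_{X+Y}=-\pi^*Y\pi$. This gives $\|Y\|\,|\pi|\leq2|y_{X+Y}|$, and
$y_X=y_{X+Y}+Y\pi$.

For $X\in\MM$ and $Y\in K\cup-K$, including $Y=0$, put
$$R(X,Y)=\int_M\big(f-f(m(X))\big)\,y_{X+Y}^*\kappa.$$
For bounded $(X,Y)$ the integrand is supported in a fixed compact set. It is
jointly continuous away from $Z=m(X)$, and by (\ref{estimate}) it is bounded by
$C|Z-m(X)|^{-2}$. Since $M$ has dimension~$3$, a ball of radius $\rho$ about
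$m(X)$ contributes $O(\rho)$, uniformly. Hence $R$ is continuous. By Step~1 it
vanishes for $Y\in-K\setminus\{0\}$, so $R(X,0)=0$. By Step~2,
$$\hat f(X+Y)=f(m(X))+R(X,Y)\quad\mbox{for }Y\in K\setminus\{0\}.$$
Thus $\hat f$ extends continuously to $\MM+K$, with value $f\circ m$ on~$\MM$.

\smallskip\noindent{\em Step 4: derivatives.}
Let $\partial$ be a derivative of finite order $j\leq k$. Convolve $\hat f$ along
$\MM$ with a smooth compactly supported approximate identity and
apply~$\partial$. This gives functions $G_l$ that are holomorphic on $\TT^+$ and
continuous on $\MM+K$. They converge locally uniformly to $\partial\hat f$ on
$\TT^+$ and to $\partial(f\circ m)$ on~$\MM$. The ball of radius $p/4$ about
$X+p$ lies in $\MM+K$. So the Cauchy estimates give $|G_l(X+p)|\leq Cp^{-j}$ for
bounded $X$ and $0<p\leq1$, uniformly in~$l$. Now consider
$$(1+\zeta^2)^{j+1}G_l(X+\zeta)\quad\mbox{on}\quad
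\{|\zeta|\leq1,\ \re\zeta\geq0\}.$$
On the semicircle we have $|1+\zeta^2|=2\re\zeta$. These functions therefore
converge uniformly on the boundary of the half-disc, uniformly for bounded~$X$.
By the maximum principle they converge uniformly on the half-disc. The limit is
continuous in $(X,\zeta)$, which shows that $\partial\hat f$ has boundary value
$\partial(f\circ m)$.
\end{proof}

\section{The twistor theory of entire conformal foliations}\label{theory}
We can now prove the global counterpart of \cite[Corollary~1]{be}, with no
assumption of real-analyticity. A constant field is induced by a constant complex
structure on all of~$\R^4$, so we leave this case aside.

\begin{thm}\label{main}
Let $1\leq k\leq\infty$, and let $U$ be a non-constant unit vector field of class
$C^k$ on\/~$\R^3$, with graph $M\subset Q$. The following are equivalent.
\begin{itemize}
\item[(i)] $U$ is conformal.
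\item[(ii)] One of\/ $\PP^+$ and\/ $\PP^-$ contains a closed complex surface $S$
that meets each line lying in that open set exactly once, and such that $S\cup M$
is a $C^k$ submanifold with boundary~$M$.
\item[(iii)] $U=J(\partial/\partial p)$ for an integrable Hermitian structure $J$
of class $C^k$ on one of the closed half-spaces $\{p\geq0\}$ and $\{p\leq0\}$.
\end{itemize}
When they hold, the twist of $U$ vanishes nowhere, and both the half-space and
$J$ are unique. The half-space is $\{p\geq0\}$ if the twist is negative and
$\{p\leq0\}$ if it is positive.
\end{thm}
\begin{proof}
By Lemma~\ref{unique}, (iii) implies~(i). If (ii) holds, then the tangent spaces
of $S\cup M$ are complex along~$M$, by continuity. So $M$ has CR dimension~$1$ and
(i) holds.

Assume~(i). By Corollary~\ref{twist} the twist has constant sign. Using
$x\mapsto-x$ if necessary, and a rotation, we may suppose that $U$ has negative
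twist and is normalised. Applying Theorem~\ref{extend} to the components of
$(\xi,\pi)$ gives a holomorphic map
$$\hat m=(\hat\xi,\hat\pi):\TT^+\to\C^4$$
with boundary value~$m$. The identities
$$\hat\xi(A)=A\hat\pi(A)\quad\mbox{and}\quad\lambda(\hat m(A))=1$$
hold for the boundary values and hence on~$\TT^+$. Together they show that
$\hat\pi$ vanishes nowhere. Therefore $x\mapsto[\hat\pi(x)]$ defines a Hermitian
structure $J$ on the half-space $\{p>0\}=\R^4\cap\TT^+$. By Theorem~\ref{extend}
it is of class $C^k$ up to the boundary, where it induces~$U$. Its graph is
$S=\{[\hat m(x)]\mbox{ s.t.\ }p>0\}$.

To prove integrability, let $f$ be any CR function of class $C^k$ on $M$ and let
$X\in\MM$. The complex covectors on $M$ at $m(X)$ that annihilate $H^{0,1}M$ form
a space of dimension~$2$. The two components of $dy_X$ belong to this space. They
are linearly independent over~$\C$, because $dy_X$ is injective on the real
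$3$-space $T_{m(X)}M$. Hence $df=c\,dy_X$ at $m(X)$ for some row vector~$c$.
Differentiating $y_X(m(X))=0$ in a direction $B\in\MM$ gives $dy_X(dm(B))=B\pi$,
and so $d(f\circ m)(B)=cB\pi$. In other words, the equations
$$\hat\pi_2\frac{\partial\hat f}{\partial A_{j1}}
=\hat\pi_1\frac{\partial\hat f}{\partial A_{j2}}\qquad(j=1,2)$$
hold for the boundary values. They therefore hold on~$\TT^+$. This means that
\begin{equation}\label{rankone}
d\hat f(B)=c(A)\,B\,\hat\pi(A)\quad\mbox{at }A\in\TT^+,\mbox{ for all matrices }B,
\end{equation}
where $c(A)$ is a holomorphic row vector. Apply this to the components
of~$\hat m$. As $B$ ranges over~$\R^4$, the vector $B\hat\pi$ ranges over~$\C^2$.
So the tangent spaces of $S$ are complex, and (iii) follows.

For (ii) it remains to count intersections. Suppose that $A,A'\in\TT^+$ and
$[\hat m(A')]\in L_A$. Then $B=A-A'$ annihilates $\hat\pi(A')$.
By~(\ref{rankone}), the function $t\mapsto\hat m(A'+tB)$ on $[0,1]$ satisfies a
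linear ordinary differential equation of which the constant $\hat m(A')$ is also
a solution. Thus $\hat m(A)=\hat m(A')$. Taking $A'\in\R^4$ shows that $L_A$ can
meet $S$ only at $[\hat m(A)]$. This point of $\PP^+$ lies on some $L_x$ with
$p>0$. By the same observation it equals $[\hat m(x)]$, so it does belong to~$S$.

Finally, $J$ is unique on $\{p\geq0\}$ by Lemma~\ref{unique}. If $U$ were also
induced from $\{p\leq0\}$, then Lemmas~\ref{unique} and~\ref{wood} would force $U$
to be constant.
\end{proof}

By \cite[Corollary~1]{be} and Lemma~\ref{unique}, the structure $J$ continues
across a point of $\R^3$ if and only if $U$ is real-analytic near that point.

Now let $\BB$ be the closed unit ball in~$\R^4$, and let $\nu$ be the inward unit
normal along its boundary~$S^3$.

\begin{cor}\label{ball}
For $1\leq k\leq\infty$, the equation $U=J\nu$ gives a bijection between
\begin{itemize}
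\item conformal unit vector fields $U$ of class $C^k$ on the round sphere~$S^3$;
\item orthogonal complex structures $J$ of class $C^k$ on\/~$\BB$.
\end{itemize}
The twist of $U$ vanishes nowhere, and its sign determines the orientation of~$J$.
\end{cor}
\begin{proof}
Reflect a Hermitian structure on $\{p\leq0\}$ in $\R^3$ and change its sign. The
result is a negatively oriented structure on $\{p\geq0\}$ inducing the same
field. So Theorem~\ref{main} says that a non-constant entire conformal field is
induced by exactly one orthogonal complex structure on $\{p\geq0\}$, whose
orientation is given by the sign of the twist.

These notions are conformally invariant, and for each $e\in S^3$ there is an
orientation-preserving conformal identification of $\BB\setminus\{e\}$ with
$\{p\geq0\}$. A conformal field on $S^3$ gives a non-constant field on~$\R^3$,
since a constant direction field has no continuous extension over~$\infty$. We
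obtain a unique structure on $\BB\setminus\{e\}$. The structures for two choices
of $e$ have the same orientation, so they agree by Lemma~\ref{unique} and define
$J$ on~$\BB$. The converse is also contained in Lemma~\ref{unique}.
\end{proof}

The constant structures on $\BB$ induce the {\em Hopf fields\/} on~$S^3$. These
form two $2$-spheres, one for each orientation.

\begin{cor}\label{connected}
In the $C^k$ topology, the space of conformal unit vector fields on $S^3$ has
exactly two path components, each containing one of the spheres of Hopf fields.
The real-analytic fields are dense in this space.
\end{cor}
\begin{proof}
For $0\leq t\leq1$, the structure $J_t(x)=J(tx)$ on $\BB$ is integrable. The
fields $J_t\nu$ form a continuous path from a Hopf field to~$U$, and they are
real-analytic for $t<1$. The sign of the twist is constant along any path.
\end{proof}

\section{An example---helices and their deformations}\label{example}
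Entire conformal foliations are plentiful. Let $g$ be holomorphic on
$\{\re\zeta>0\}$ and smooth up to the imaginary axis, with $\re g\geq1$. For
$(q,\alpha)\in\R^3$ consider the equations
\begin{equation}\label{family}
t=\frac{|\alpha|^2}{g(iq+t)-iq},\qquad\phi=\frac{-\alpha}{g(iq+t)-iq},
\qquad\re t\geq0.\end{equation}
If $\alpha\neq0$, the right hand side of the first equation maps the half-disc
$\{\re t\geq0,\ |t|\leq2|\alpha|^2\}$ into its interior. It therefore has a unique
fixed point. This is attracting, and so depends smoothly on $(q,\alpha)$. Near the
axis $\{\alpha=0\}$, extend $g$ smoothly with positive real part and apply the
implicit function theorem at $t=0$. The resulting solution has $\re t\geq0$, so it
is the same one. Hence $\phi$ is smooth on~$\R^3$.

By~(\ref{xi}), the graph of $\phi$ off the axis lies in the complex surface
$$\xi_2+g(\xi_1)z=0.$$
Thus (\ref{conformal}) holds off the axis, and everywhere by continuity. Along the
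axis,
$$\partial\phi/\partial\alpha=-1/(g(iq)-iq).$$
So the twist is negative, and the foliation determines~$g$.

The choice $g=1$ gives a Hopf field in stereographic co\"ordinates. The choice
$g=\zeta+1$ gives
$$U=\frac{(1,\,2s,\,-2r)}{\sqrt{1+4r^2+4s^2}},$$
whose leaves are the orbits of a screw motion. This field does not extend
to~$S^3$. The choice $g=\zeta+2+\exp(-1/\sqrt\zeta)$ gives a smooth entire
conformal foliation that is not real-analytic at the origin.

\section{Closed null $1$-forms}\label{forms}
In \cite[Theorem~7]{be}, germs of real-analytic closed null $1$-forms are matched
with germs of complex Lagrangian surfaces in~$\C^4$. This result also has a global
counterpart without real-analyticity. Put
$$\vartheta=\det(\xi,d\pi)+\det(\pi,d\xi).$$
Then $d\vartheta$ is twice the symplectic form used in~\cite{be}. Since $\R^3$ is
simply connected, every nowhere vanishing null complex $1$-form of class $C^k$ on
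$\R^3$ can be written as
$$\omega=\det(\psi,dx\,\psi)
=\psi_1^2\,d\alpha-2i\psi_1\psi_2\,dq+\psi_2^2\,d\bar\alpha$$
for a $C^k$ map $\psi:\R^3\to\C^2\setminus\{0\}$, unique up to sign. As $x$ is
trace-free, $\omega$ is the pull-back of $\vartheta$ by $x\mapsto(x\psi,\psi)$.

\begin{thm}\label{lagrangian}
Suppose that $k\geq1$ and that $[\psi]$ is not constant. Then $\omega$ is closed
if and only if $\psi$ has a nowhere vanishing $C^k$ extension to one of the closed
half-spaces such that $x\mapsto(x\psi,\psi)$ embeds the open half-space as a
complex Lagrangian surface in~$\C^4$.
\end{thm}
\begin{proof}
Given such an extension, the pull-back of $d\vartheta$ vanishes up to the
boundary, so $d\omega=0$.

Conversely, suppose that $d\omega=0$. The equation $\omega\wedge d\omega=0$ says
that $U=[\psi]$ is conformal~\cite[\S8]{be}. We may assume that we are in the
setting of~\S\ref{extension}. On $M$ write $\psi=\mu\pi$. Then
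$\omega=\mu^2\vartheta$ and
$$0=2\mu\,d\mu\wedge\vartheta+\mu^2\,d\vartheta.$$
Both $\vartheta$ and $d\vartheta$ have zero contraction with $H^{0,1}M$, and
$\vartheta$ vanishes nowhere on~$M$. Hence $\mu$ is a CR function. So is $1/\mu$,
and the product of their extensions is~$1$. Thus $\hat\mu$ vanishes nowhere, and
we extend $\psi$ as $\hat\mu\hat\pi$. The embedding in the statement is then the
restriction of $\hat\mu\hat m$, and its image is complex by~(\ref{rankone}). The
holomorphic $2$-form $(\hat\mu\hat m)^*d\vartheta$ on $\TT^+$ has boundary value
$m^*d\omega=0$, so it vanishes.
\end{proof}

\section{The failure of real-analyticity}\label{generic}
Holland and Sparling~\cite[\S4]{hs} construct a strictly pseudoconvex CR
submanifold of $Q$ whose one-sided extension cannot be continued across one
point. They ask whether this can happen at every point. By the remark after
Theorem~\ref{main}, the following result shows that it can.

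\begin{thm}\label{baire}
In the space of smooth conformal unit vector fields on~$S^3$, with the $C^\infty$
topology, the nowhere real-analytic fields contain a dense $G_\delta$ set.
\end{thm}
\begin{proof}
This space is closed in a Fr\'echet space, so Baire's theorem applies. Take a
countable base of round balls $B\subset S^3$, each with a stereographic chart
centred at its centre. Let $F_{B,N}$ be the set of conformal fields that, as unit
vector fields in this chart, satisfy $|\nabla^jU|\leq N^{j+1}j!$ on $B$ for
all~$j$. These sets are closed. A field that is real-analytic near some point
belongs to one of them, with $N$ an integer. It suffices to show that each has
empty interior.

Let $U\in F_{B,N}$ be normalised. By \cite[Corollary~1]{be} its graph near the
origin lies in a unique germ of a complex surface $z=\Phi(\xi_1,\xi_2)$. We claim
that $\Phi$ is holomorphic on a ball $\{|\xi|<\rho\}$, where $\rho$ depends only
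on~$N$. Indeed, $\phi$ extends holomorphically in the independent variables
$(q,\alpha,\bar\alpha)$, with $|\phi|\leq1$, to a polydisc depending only on~$N$.
Setting $\bar\alpha=0$ in (\ref{xi}) gives
$$\phi=\Phi(iq,\alpha-iq\phi).$$
The map $(q,\alpha)\mapsto(iq,\alpha-iq\phi)$ has a fixed invertible derivative at
the origin and is uniformly bounded. So it has a holomorphic inverse on a ball of
fixed radius, which proves the claim.

Suppose that $F_{B,N}$ has an interior point~$U$. By Corollary~\ref{connected} we
may take $U$ to be real-analytic on~$S^3$. We may also suppose it normalised and
of negative twist. By \cite[Corollary~1]{be} its graph $\overline M$ lies in a
complex surface $S'$ that is a graph over a neighbourhood of $S^3$ in~$S^4$.
Choose $\epsilon<\rho$ as in Lemma~\ref{chart}, and shrink $S'$ so that
$\lambda\neq0$ on its closure. The maps
$$\Psi_t[\xi_1,\xi_2,\pi_1,\pi_2]
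=[\xi_1,\xi_2,\pi_1,\pi_2+t\,\pi_1\xi_1/\lambda]$$
are automorphisms of $\{\lambda\neq0\}$ that tend to the identity as $t\to0$. For
small~$t$, the surface $\Psi_t(S')$ is again a graph near~$S^3$. It induces a
normalised conformal field~$U_t$, and $U_t\to U$ smoothly. Near the origin this
surface is
$$z=\Phi(\xi_1,\xi_2)+\frac{t\,\xi_1}{\xi_1+\epsilon}.$$
For $t\neq0$ the right hand side has a pole in $\{|\xi|<\rho\}$. So
$U_t\notin F_{B,N}$, a contradiction.
\end{proof}

\section{A counterexample---the radial foliation}\label{counter}
The domains in Theorem~\ref{main} and Corollary~\ref{ball} are the only ones on
which the global extension always exists.

\begin{thm}\label{sharp}
For a non-empty open set\/ $\Omega\subseteq S^3$ the following are equivalent.
\begin{itemize}
\item Every smooth conformal field on\/ $\Omega$ is induced by an orthogonal
complex structure on the interior of\/ $\BB$ that is of class $C^1$ up
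to\/~$\Omega$.
\item $S^3\setminus\Omega$ has at most one point.
\end{itemize}
\end{thm}
\begin{proof}
We have shown that the second condition implies the first. If $\Omega$ omits two
points, place them at $0$ and $\infty$ and take $U=x/|x|$ on
$\Omega\subseteq\R^3\setminus\{0\}$. This field is induced by the Hermitian
structure $n=(x-p)/|x-p|$ on the complement of the $p$-axis in~$\R^4$, which is
familiar from~\cite{sv}. Since $x\pi=(p+i|x-p|)\pi$, its graph lies in the
non-singular quadric $\det(\xi,\pi)=0$, so it is integrable. It has no continuous
extension to any point of the $p$-axis. By Lemma~\ref{unique}, an integrable
Hermitian structure on either open half-space that induces $U$ on $\Omega$ would
agree with it off the axis. So there is none.
\end{proof}

On a general domain there remains a local statement. It is obtained as
in~\cite{bw,hs}, with Lewy's theorem replaced by that of Tr\'epreau~\cite{t}. The
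latter says that if a smooth real hypersurface in $\C^2$ contains no germ of a
non-singular complex curve through a given point, then CR functions near that point
extend holomorphically to one side. For smooth functions the extension is smooth up
to the hypersurface~\cite[\S7.5]{ber}.

\begin{thm}\label{localthm}
Let $U$ be a smooth conformal field near $0\in\R^3$. Suppose that no germ at $0$
of a round sphere or plane is everywhere orthogonal to~$U$. Then $U$ is induced
near $0$ by a smooth integrable Hermitian structure on a half-ball.
\end{thm}
\begin{proof}
Normalise~$U$. In the co\"ordinates (\ref{xi}), $M$ is locally the graph
$z=\Phi(\xi)$ of a smooth CR function on a real hypersurface $\Sigma\subset\C^2$.
A complex curve in $\Sigma$ through $0$ would lift to a complex curve $Z(\zeta)$
in~$M$. Polarising $\langle Z(\zeta),Z(\zeta)\rangle=0$ gives
$\langle Z(\zeta),Z(\zeta')\rangle=0$, so this curve would be an open piece of a
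line in~$Q$. By (\ref{sphere}) and~(\ref{plane}), this is excluded. Hence $\Phi$
extends smoothly to a neighbourhood of~$0$, holomorphically on one side
of~$\Sigma$. Its graph is transverse to the fibre $\{\xi=0\}$. It therefore defines
a smooth Hermitian structure near $0\in\R^4$ that induces $U$ and is integrable on
one side of~$\R^3$.
\end{proof}

The hypothesis cannot be omitted. The curves parallel to a smooth plane curve,
together with their translates perpendicular to the plane, form a conformal
foliation~\cite[\S9]{be}. Choose the curve to be straight on one side of $0$ but in
no neighbourhood of~$0$. Then $U$ is constant on an open set with $0$ in its
boundary. By Lemma~\ref{unique}, an extension to either half-ball would be
constant, and $U$ is not.

\section{Further consequences---the Kerr Theorem}\label{kerr}
Identify the event $(x,t)$ of Minkowski space with $x-it\in\MM$. A unit vector
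field $U$ on $\R^3$ determines the null rays $t\mapsto(x+tU(x),t)$. Near $\{t=0\}$
these form a congruence, which is shear-free exactly when $U$ is
conformal~\cite{bw,be}. The Kerr Theorem~\cite[Theorem~7.4.8]{NT} describes the
real-analytic shear-free congruences locally by complex surfaces in~$\CP_3$.

By~(\ref{sphere}), the rays through an event $X$ correspond to the points of
$L_X\cap M$. Theorem~\ref{once} therefore says that the rays of an entire conformal
foliation never cross or focus, and that they fill Minkowski space. So entire
conformal fields of class $C^k$ correspond exactly to shear-free ray congruences of
class $C^k$ on all of Minkowski space. Theorem~\ref{main} and its proof now give a
Kerr Theorem for these congruences with no assumption of real-analyticity.

\begin{cor}
Consider a shear-free ray congruence of class $C^1$ on all of Minkowski space whose
rays are not all parallel. Its rays form the boundary, in $Q\setminus\II$, of a
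closed complex surface in\/ $\PP^+$ or\/~$\PP^-$. Its direction field
$\MM\to\CP_1$ is the boundary value of a holomorphic map on the whole of the
corresponding tube\/ $\TT^+$ or\/~$\TT^-$.
\end{cor}

\end{document}
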